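\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\Hd}{\mathcal H_d(\P^k)}
\newcommand{\lam}{\lambda}

\newtheorem{teo}{Theorem}[section]
\newtheorem{defi}[teo]{Definition}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{lemma}[teo]{Lemma}
\newtheorem{prop}[teo]{Proposition}

\title{Attracting cycles near Latt\`es maps in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the perturbations of Latt\`es maps of $\P^k$, for $k\geq 2$. We prove that every such map of degree $d\geq 3$ is a limit of endomorphisms of the same degree with an attracting cycle. Hence it is not robustly transitive, and its Fatou set does not stay empty under perturbation. More generally, we prescribe all the $k$ multipliers of a number of cycles which grows like $d^{k-1}$.

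The cycles that we construct pass $k$ times near the critical set. After rescaling, each passage multiplies one direction by a factor that can be tuned independently of the others. An inverse eigenvalue theorem then provides factors for which the return map has nilpotent differential.
\end{abstract}

\maketitle

\section{Introduction}

Latt\`es maps are the endomorphisms of $\P^k$ obtained as finite quotients of affine dilations of complex tori. They are the basic examples of everywhere chaotic holomorphic dynamics: their Fatou set is empty, and the support of their equilibrium measure is all of $\P^k$. They are also characterized by the absolute continuity of this measure, and by the minimality of its Lyapunov exponents \cite{BD}. We denote by $\Hd$ the space of holomorphic endomorphisms of $\P^k$ of degree $d$. The question addressed here is whether this chaotic behaviour persists under small perturbations in $\Hd$.

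For rational maps the answer is negative. Every parameter in the bifurcation locus is a limit of maps with an attracting cycle, and Latt\`es maps belong to this locus. They are even limits of hyperbolic maps, by results of Bassanelli--Berteloot \cite{BaBe} and Buff--Gauthier \cite{BG}.

In higher dimension, the bifurcation locus was defined by Berteloot, Bianchi and Dupont \cite{BBD}, who showed that it contains the isolated Latt\`es maps. Berteloot and Bianchi \cite{BeBi} proved that its Hausdorff dimension is maximal at these maps. Biebler \cite{Bie} proved that the Latt\`es maps of $\P^2$ of large degree lie in the closure of its interior, which is non-empty by \cite{Duj}. However, these results do not produce any Fatou component. A bifurcation in the sense of \cite{BBD} lets \emph{one} multiplier of a repelling cycle cross the unit circle, and the cycle then becomes a saddle. Attracting cycles were obtained from homoclinic tangencies by Gavosto \cite{Gav} and Buzzard \cite{Buz}, but for maps of a very different nature. The symmetric products of one-variable Latt\`es maps (see \cite{GHK}) can be handled by the one-dimensional theory. To our knowledge, the question was open for general Latt\`es maps.

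We answer it in every dimension, and in every degree but two.

\begin{teo}\label{t:main}
Let $k\geq 2$ and $d\geq 3$. Every Latt\`es map of degree $d$ on $\P^k$ is a limit in $\Hd$ of endomorphisms with an attracting cycle.
\end{teo}

The Latt\`es map need not be isolated, and no assumption is made on the group that defines it. The condition $d\geq3$ is only used in Lemma \ref{l:two} and to ensure that the bound of Proposition \ref{p:rank} is at least $k$. Our result does not cover quadratic Latt\`es maps, although it applies to their higher iterates. We also do not claim that attracting cycles are dense in a whole neighbourhood of a Latt\`es map.

Theorem \ref{t:main} is a particular case of a statement in which the multipliers are arbitrary. The \emph{multipliers} of a cycle of exact period $N$ are the $k$ eigenvalues of the differential of the $N$-th iterate at one of its points. Set
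\[
\kappa(k,d):=\left\lfloor \frac1{2k}\left(\binom{d+k-2}{k-1}+1\right)\right\rfloor .
\]
This integer is at least $1$ for $k\geq2$ and $d\geq3$, and it is equivalent to $d^{k-1}/(2\,k!)$ as $d\to\infty$.

\begin{teo}\label{t:mult}
Let $f$ be a Latt\`es map of degree $d\geq3$ on $\P^k$, with $k\geq2$, and set $\kappa=\kappa(k,d)$. For all $w^1,\dots,w^\kappa\in\C^k$ there is a sequence of maps converging to $f$ in $\Hd$, each of which has $\kappa$ distinct cycles with respective multipliers $w^1,\dots,w^\kappa$. The periods of these cycles tend to infinity.
\end{teo}

The proof has an analytic, an algebraic and a geometric part.

The first one describes an orbit of the perturbed map that comes close to the critical set, follows the postcritical set for a long time, and then leaves it. We call this a \emph{passage}. In the flat coordinates of the torus, and up to a large scalar, the differential along a passage fixes a hyperplane and multiplies the normal direction by a factor $t$. This factor can take any complex value, and it is controlled by one linear form on the tangent space of $\Hd$. The rescaling, given in Section \ref{s:passage}, is in the spirit of those used near Misiurewicz parameters in one variable \cite{Tan,McM,BG}.

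The second part shows that a product of $k$ such linear maps, with independent normals, is nilpotent for a suitable choice of the factors, and that this choice is isolated. We reduce this to Friedland's solution of the multiplicative inverse eigenvalue problem \cite{Fri}, see Section \ref{s:algebra}.

The third part provides enough passages with independent linear forms. Here we use that the critical set has positive dimension, so that it carries many Misiurewicz relations which can be broken separately. Independent relations of this kind were constructed for polynomial skew products in \cite{AB}, see also \cite{GTV}. For Latt\`es maps we get them from a direct count, in Section \ref{s:rank}. The three parts are combined in Section \ref{s:proof}.

\medskip

Let us mention two consequences. The first one is the answer to our initial question.

\begin{cor}\label{c:robust}
Let $f$ be a Latt\`es map of degree $d\geq3$ on $\P^k$, with $k\geq 2$. Then $f$ is in the closure of an open subset of $\Hd$ whose elements have a non-empty Fatou set, are not topologically transitive, and have an equilibrium measure without full support.
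\end{cor}

The second one uses that the multipliers are prescribed exactly. Recall that a \emph{Siegel domain} is a Fatou component on which some sequence of iterates $f^{n_j}$, with $n_j\to\infty$, converges to the identity.

\begin{cor}\label{c:siegel}
Every Latt\`es map of degree $d\geq3$ on $\P^k$, with $k\geq2$, is a limit in $\Hd$ of endomorphisms with a Siegel domain.
\end{cor}

\section{Notations and preliminary results}\label{s:prelim}

\subsection{Latt\`es maps and their lifts}
We endow $V:=\C^k$ with its standard Hermitian product. As in \cite{Dup,BD}, a map $f\in\Hd$ is a \emph{Latt\`es map} if there exist
\begin{itemize}
\item a discrete group $\Gamma$ of affine maps of $V$ with unitary linear parts, whose translations form a lattice $\Lambda$ of rank $2k$;
\item a holomorphic map $\Theta\colon V\to\P^k$ which identifies $\P^k$ with $V/\Gamma$;
\item an affine map $\mathcal D$, whose linear part is $\sqrt d$ times a unitary map, such that $f\circ\Theta=\Theta\circ\mathcal D$.
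\end{itemize}
We fix these objects for the rest of the paper, with $k\geq2$ and $d\geq3$. We denote by $G$ the finite group of the linear parts of the elements of $\Gamma$.

A \emph{lift} of $f^n$ is an affine map $\psi$ such that $\Theta\circ\psi=f^n\circ\Theta$. Since $\Gamma$ is countable, the lifts of $f^n$ are exactly the maps $\gamma\circ\mathcal D^n$ with $\gamma\in\Gamma$.

\begin{lemma}\label{l:scalar}
The group $G$ acts irreducibly on $V$. If $\psi$ is a lift of $f^n$, then $\psi\Gamma\psi^{-1}\subset\Gamma$, and some power of $\psi$ has a scalar linear part.
\end{lemma}

\begin{proof}
The space $H^2(\P^k,\C)$ has dimension $1$. It is the $\Gamma/\Lambda$-invariant part of $H^2(V/\Lambda,\C)$, that is, the space of constant $G$-invariant $2$-forms. A non-trivial invariant orthogonal splitting of $V$ would give two independent such forms. Hence $G$ is irreducible.

For $\gamma\in\Gamma$, the map $\psi\gamma$ is a lift of $f^n$, so that $\psi\gamma\psi^{-1}\in\Gamma$. The linear part of $\psi$ thus normalizes the finite group $G$. One of its powers commutes with $G$, and is scalar by Schur's lemma.
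\end{proof}

\subsection{Mirrors and ramification}
A \emph{mirror} is an affine hyperplane $H\subset V$ which is pointwise fixed by a non-trivial element of $\Gamma$. These elements form, with the identity, a cyclic group, whose order $w(H)$ is the \emph{weight} of $H$. The linear part $g$ of a generator preserves $\Lambda$. Its real trace $2(k-1)+2\cos(2\pi/w(H))$, for a suitable choice of the generator, is therefore an integer, so that
\begin{equation}\label{e:six}
w(H)\in\{2,3,4,6\}.
\end{equation}
The sum of the powers of $g$ preserves $\Lambda$ and maps $V$ onto the direction of $H$. Hence the vectors of $\Lambda$ parallel to $H$ form a lattice in this direction.

The family of the mirrors is locally finite. Since $V/\Gamma$ is smooth, the Chevalley--Shephard--Todd theorem shows that the stabilizer of any point is generated by reflections. So $\Theta$ is a local biholomorphism outside the mirrors. Near a point lying on exactly one mirror $H$, we have
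\begin{equation}\label{e:local}
\Theta(v',v'')=\chi\big(v',(v'')^{w(H)}\big),
\end{equation}
where $(v',v'')$ are orthogonal affine coordinates centred at the point, $H=\{v''=0\}$, and $\chi$ is a local chart of $\P^k$. Mirrors do exist, since $V$ is not a covering of $\P^k$.

The image of the union of the mirrors is an algebraic hypersurface $D$. By Lemma \ref{l:scalar}, lifts send mirrors to mirrors, and so $f(D)\subset D$. For an irreducible hypersurface $Z\subset\P^k$, we set $w(Z):=w(H)$ if $Z=\Theta(H)$ for a mirror $H$, and $w(Z):=1$ otherwise. This is the ramification index of $\Theta$ over $Z$. Hence the multiplicity of $Z$ in $f^*(f(Z))$ is the integer
\[
e(Z)=w(f(Z))/w(Z).
\]
We say that $Z$ is \emph{ramified} if $e(Z)\geq2$.

\begin{lemma}\label{l:two}
There is a component $Y$ of $D$ such that all the hypersurfaces $f^j(Y)$, $j\geq0$, have the same weight $M$, and a general point of $Y$ has two distinct preimages lying on ramified hypersurfaces.
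\end{lemma}

\begin{proof}
Every component of $D$ is preperiodic, and the weight is constant along a cycle of components. Let $M$ be the smallest weight of a periodic component. Let $\mathcal Y$ be the set of components $Y$ with $w(f^j(Y))=M$ for all $j\geq0$. A hypersurface mapped onto an element of $\mathcal Y$ either belongs to $\mathcal Y$ or is ramified. We denote by $\mathcal Z$ the set of those of the second kind. Then
\[
f^*\Big(\sum_{Y\in\mathcal Y}Y\Big)=\sum_{Y\in\mathcal Y}Y+\sum_{Z\in\mathcal Z}e(Z)Z .
\]
The degree $\delta(Z)$ of $f\colon Z\to f(Z)$ satisfies $\delta(Z)\deg f(Z)=d^{k-1}\deg Z$. Setting $r(Y):=\sum_{Z\in\mathcal Z,\,f(Z)=Y}e(Z)\delta(Z)$ and comparing degrees, we get
\begin{equation}\label{e:count}
\sum_{Y\in\mathcal Y}r(Y)\deg Y=d^{k-1}(d-1)\sum_{Y\in\mathcal Y}\deg Y .
\end{equation}

Assume that no element of $\mathcal Y$ satisfies the statement. Then each $Y\in\mathcal Y$ is the image of at most one $Z\in\mathcal Z$, and $\delta(Z)=1$. By \eqref{e:six} we have $r(Y)\leq M\leq6$. As $d^{k-1}(d-1)\geq6$, the identity \eqref{e:count} forces $(k,d)=(2,3)$, $M=6$, and $e(Z)=6$, $w(Z)=1$ for all $Z\in\mathcal Z$.

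By the choice of $M$, all periodic components now have weight $6$. Hence, for any ramified $Z$, there is $j\geq0$ with $f^j(Z)\in\mathcal Z$. Since $w(f^j(Z))\geq2$ for $j\geq1$, we must have $j=0$. So the degree of the ramification divisor $\sum(e(Z)-1)Z$ is a multiple of $5$. This is absurd, because this degree is $(k+1)(d-1)=6$.
\end{proof}

\subsection{A periodic point on the postcritical set}\label{ss:p}
We fix $Y$ and $M\geq2$ as in Lemma \ref{l:two}.

\begin{lemma}\label{l:p}
After a translation of the origin of $V$, the following properties hold.
\begin{enumerate}
\item There are $q\geq1$ and $\alpha\in\C$, with $|\alpha|>1$, such that $v\mapsto\alpha v$ is a lift of $f^q$.
\item The origin lies on exactly one mirror $H_0$, and $w(H_0)=M$.
\item The iterated preimages of $p:=\Theta(0)$ that belong to $Y$ are dense in $Y$. The forward orbit of any of them contains no critical point of $f$.
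\end{enumerate}
\end{lemma}

\begin{proof}
Take $j$ such that $f^j(Y)$ is periodic. Let $H$ and $H_0$ be mirrors over $Y$ and $f^j(Y)$. As $\Gamma$ acts transitively on the mirrors over a given component, there are a lift $\psi$ of $f^j$ with $\psi(H)=H_0$, and a lift $\phi$ of a positive iterate of $f$ with $\phi(H_0)=H_0$. By Lemma \ref{l:scalar} we may assume that the linear part of $\phi$ is a scalar $\beta$, and we have $|\beta|>1$.

Let $\Lambda_0$ be the lattice of the vectors of $\Lambda$ parallel to $H_0$. The maps $\phi^i+\omega$, $\omega\in\Lambda_0$, are lifts that preserve $H_0$. Their fixed points form a translate of $(\beta^i-1)^{-1}\Lambda_0$ in $H_0$. For $i$ large, one of these points lies on no other mirror. Taking it as the origin gives (1) and (2).

The points $\psi^{-1}(\alpha^{-i}\omega)$, with $i\geq0$ and $\omega\in\Lambda_0$, are dense in $H$, and their images by $\Theta$ are iterated preimages of $p$. Let now $y\in Y$ be any iterated preimage of $p$. Lifts send distinct mirrors to distinct mirrors. Hence any point of $V$ over the forward orbit of $y$ lies on exactly one mirror, and this mirror has weight $M$. In the charts given by \eqref{e:local}, the map $f$ is then linear and invertible along this orbit.
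\end{proof}

Let $\nu$ be a unit vector orthogonal to $H_0$. From now on we write $v=(v',v'')$ for the point $v'+v''\nu$, with $v'\in H_0$ and $v''\in\C$. We denote by $\chi$ the chart at $p$ given by \eqref{e:local}, and by $(x,u)\in H_0\times\C$ its coordinates. In this chart, $D=\{u=0\}$ and $f^q$ is the map $(x,u)\mapsto(\alpha x,\alpha^Mu)$.

We fix $r>0$ so small that this description holds on a neighbourhood of
\[
\mathcal U:=\{|x|\leq r,\ |u|\leq r\},
\]
and that the sets $f^j(\chi(\mathcal U))$, $0\leq j\leq q$, contain no critical point of $f$.

Finally, we write $f=[F]$ with $F$ in the space $\mathcal P$ of $(k+1)$-tuples of homogeneous polynomials of degree $d$. For $\lam\in\mathcal P$ close to $0$, we set $f_\lam:=[F+\lam]\in\Hd$.

\section{Passages near the critical set: a rescaling limit}\label{s:passage}

\begin{defi}
A \emph{passage} of length $n$ is a lift $\psi$ of $f^n$ such that $\psi^{-1}(0)$ lies on no mirror, where $n$ is a positive multiple of $q$. We set $\theta_\psi:=\Theta\circ\psi^{-1}$, and we call $c_\psi:=\theta_\psi(0)$ the \emph{entry point} of $\psi$.
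\end{defi}

Thus $c_\psi\notin D$, the map $\theta_\psi$ is a chart at $c_\psi$, and $f^n\circ\theta_\psi=\Theta$. Since $\psi$ is of the form $\gamma(\alpha^{n/q}\,\cdot)$, its linear part is a scalar multiple of an element of $G$. Consider the maps
\[
E_\lam:=\chi^{-1}\circ f_\lam^n\circ\theta_\psi,\qquad R_\lam:=\chi^{-1}\circ f_\lam^q\circ\chi .
\]
We have $E_0(v)=(v',(v'')^M)$ and $R_0(x,u)=(\alpha x,\alpha^Mu)$. Let $a_\psi$ and $b$ be the differentials at $\lam=0$ of the $u$-coordinates of $E_\lam(0)$ and $R_\lam(0)$. We define a linear form on $\mathcal P$ by
\begin{equation}\label{e:ell}
\ell_\psi:=a_\psi+\frac{b}{\alpha^M-1}.
\end{equation}
It is the speed at which $f_\lam^n(c_\psi)$ moves away from the continuation of $p$, in the direction normal to $D$.

\begin{prop}\label{p:limit}
Let $\psi$ be a passage of length $n$. There is $r_0>0$ such that, for $|v|\leq r_0$, $|\mu|\leq r_0$, $m$ large and $\lam=\alpha^{-Mm}\mu$, the points
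\[
z_j:=R_\lam^j\circ E_\lam(\alpha^{-m}v),\qquad 0\leq j\leq m,
\]
belong to $\mathcal U$. Moreover, uniformly in $(v,\mu)$,
\[
z_m\longrightarrow\big(v',\,(v'')^M+\ell_\psi(\mu)\big)\quad\mbox{ as } m\to\infty .
\]
\end{prop}

\begin{proof}
Choose $r_0\leq r/2$ such that, for $|v|,|\mu|\leq r_0$,
\begin{equation}\label{e:r0}
|v''|^M+|a_\psi(\mu)|+\frac{|b(\mu)|}{|\alpha|^M-1}\leq\frac r2 .
\end{equation}
Write $z_j=(x_j,u_j)$ and set $\xi_j:=\alpha^{m-j}x_j$, $\eta_j:=\alpha^{M(m-j)}u_j$.

The difference $E_\lam(z)-E_0(z)$ is $O(|\lam|)$, and its $u$-coordinate is equal to $a_\psi(\lam)+O(|\lam|(|\lam|+|z|))$. The same holds for $R_\lam-R_0$ on $\mathcal U$, with $b$ in place of $a_\psi$. As $M\geq2$, we first obtain
\[
\xi_0=v'+O(|\alpha|^{-m}),\qquad \eta_0=(v'')^M+a_\psi(\mu)+O(|\alpha|^{-m}).
\]
Assume that $j<m$ and $|\xi_j|,|\eta_j|\leq r$. Then $z_j\in\mathcal U$ and $|z_j|=O(|\alpha|^{j-m})$. It follows that
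\[
\xi_{j+1}=\xi_j+O(|\alpha|^{-m-j}),\qquad
\eta_{j+1}=\eta_j+\alpha^{-M(j+1)}b(\mu)+O(|\alpha|^{-m-(M-1)j}),
\]
with constants that do not depend on $j$ and $m$. The sum over $j$ of the error terms is $O(|\alpha|^{-m})$. By \eqref{e:r0} and induction, for $m$ large we have $|\xi_j|,|\eta_j|\leq r$ for all $j\leq m$. Since $z_m=(\xi_m,\eta_m)$ and $\sum_{j\geq0}\alpha^{-M(j+1)}=(\alpha^M-1)^{-1}$, the assertion follows.
\end{proof}

\section{Nilpotent products: an algebraic criterion}\label{s:algebra}

For a unit vector $\omega\in V$ and $t\in\C$, we set
\[
B_\omega(t):=I+(t-1)\,\omega\omega^* .
\]
This map fixes $\omega^\perp$ and multiplies $\omega$ by $t$.

\begin{prop}\label{p:nil}
Let $\nu_1,\dots,\nu_k$ be linearly independent unit vectors, and set
\[
\Pi(t):=B_{\nu_k}(t_k)\cdots B_{\nu_1}(t_1),\qquad t\in\C^k .
\]
Then the set of $t\in\C^k$ for which $\Pi(t)$ is nilpotent has an isolated point.
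\end{prop}

The proof starts with the classical matrix form of the successive over-relaxation method. It ends with the argument of \cite{Fri}, which we include.

\begin{proof}
Let $N$ be the matrix with columns $\nu_i$. Let $Q:=N^*N$, and let $L$ be the strictly lower triangular part of $Q$. Assume that $t_i\neq1$ for all $i$, and let $W$ be the diagonal matrix with entries $s_i:=(1-t_i)^{-1}$.

Given $z_0\in V$, set $z_i:=B_{\nu_i}(t_i)z_{i-1}$. Then $z_i=z_{i-1}-\beta_i\nu_i$, where
\[
s_i\beta_i=\nu_i^*z_{i-1}=\nu_i^*z_0-\sum_{j<i}Q_{ij}\beta_j .
\]
In other words, $(W+L)\beta=N^*z_0$ and $\Pi(t)z_0=z_0-N\beta$. Hence
\[
N^{-1}\Pi(t)N=I-(W+L)^{-1}Q .
\]
So $\Pi(t)$ is nilpotent if and only if all the eigenvalues of $Q^{-1}(W+L)$ are equal to $1$.

Let now $s$ be any point of $\C^k$. The $j$-th elementary symmetric function of the eigenvalues of $Q^{-1}(W+L)$ is a polynomial in $s$ of degree $j$, with leading part
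\[
\sum_{|J|=j}\det\big((Q^{-1})_{J,J}\big)\prod_{i\in J}s_i .
\]
The matrix $Q^{-1}$ is positive definite, so its principal minors are non-zero. If $s\neq0$ has exactly $j$ non-zero coordinates, the sum above has exactly one non-zero term. The $k$ leading parts thus have no common zero besides the origin.

By B\'ezout's theorem, the set of $s\in\C^k$ for which all the eigenvalues of $Q^{-1}(W+L)$ are equal to $1$ is finite and non-empty. For such an $s$ we have $s_1\cdots s_k=\det Q\neq0$, and so $s$ corresponds to a point $t$. Therefore the open set $\{t_i\neq1\mbox{ for all }i\}$ contains a finite and positive number of points at which $\Pi(t)$ is nilpotent.
\end{proof}

\section{Creating independent passages: a geometric method}\label{s:rank}

The orbit of an entry point eventually reaches the cycle of $p$, which contains no critical point. We can thus speak of the \emph{last critical point} of a passage, that is, the last critical point of $f$ in the orbit of its entry point.

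\begin{prop}\label{p:rank}
There exist at least $\frac12\binom{d+k-2}{k-1}$ passages whose forms $\ell_\psi$ are linearly independent and whose last critical points are pairwise distinct.
\end{prop}

\begin{proof}
By Lemma \ref{l:two}, there are a non-empty open subset $\Omega$ of the regular part of $Y$ and two holomorphic maps $\zeta,\zeta'\colon\Omega\to\P^k$ such that
\[
f\circ\zeta=f\circ\zeta'=\mathrm{id},\qquad \zeta(y)\neq\zeta'(y)\ \mbox{ for all } y\in\Omega,
\]
and whose images lie in ramified hypersurfaces $Z$ and $Z'$. Let $\Phi$ be a reduced homogeneous equation of $Y$. Up to shrinking $\Omega$, we can choose
\begin{itemize}
\item holomorphic lifts $X,X'\colon\Omega\to\C^{k+1}\setminus\{0\}$ of $\zeta,\zeta'$ with $F(X)=F(X')$;
\item a vector $\epsilon\in\C^{k+1}$ such that $\partial_\epsilon\Phi(F(X))$ does not vanish on $\Omega$;
\item linear forms $A_1,A_2$ such that $A_1(X)A_2(X')-A_2(X)A_1(X')$ does not vanish on $\Omega$.
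\end{itemize}

Let $\Omega_0\subset\Omega$ be the set of iterated preimages of $p$, which is dense by Lemma \ref{l:p}. Take $y\in\Omega_0$ and fix $n(y)$ with $f^{n(y)}(y)=p$. The sets $\mathcal D^{-j}(\Theta^{-1}(\zeta(y)))$ become dense in $V$ as $j\to\infty$. So there are $j$ and $c\notin D$ with $f^j(c)=\zeta(y)$. All the preimages of $c$ are also outside $D$, hence we may assume that $q$ divides $j+1+n(y)$. This gives a passage $\psi_y$ with entry point $c$. We construct $\psi'_y$ from $\zeta'(y)$ in the same way. By Lemma \ref{l:p}, the last critical points of these passages are $\zeta(y)$ and $\zeta'(y)$. In particular, the passages constructed in this way have pairwise distinct last critical points.

Let $R$ be the dimension of the span of the forms $\ell_{\psi_y}$ and $\ell_{\psi'_y}$, for $y\in\Omega_0$. It remains to prove that $2R\geq\binom{d+k-2}{k-1}$.

Let $\xi_y$ be the differential at $y$ of the $u$-coordinate of $\chi^{-1}\circ f^{n(y)}$. It vanishes on $T_yY$, and it is non-zero by Lemma \ref{l:p}. Since $Z$ and $Z'$ are ramified, we have
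\[
\xi_y\circ df_{\zeta(y)}=0,\qquad\xi_y\circ df_{\zeta'(y)}=0 .
\]
Let us compute $a_{\psi_y}$ and $a_{\psi'_y}$ by the chain rule. The steps before $\zeta(y)$ and $\zeta'(y)$ do not contribute, by the above identities. The last $n(y)$ steps give the same contribution to both. Denoting by $\dot f_\lam$ the derivative of $t\mapsto f_{t\lam}$ at $t=0$, we deduce from \eqref{e:ell} that
\[
\ell_{\psi_y}(\lam)-\ell_{\psi'_y}(\lam)=\xi_y\big(\dot f_\lam(\zeta(y))-\dot f_\lam(\zeta'(y))\big).
\]
Take $\lam=h\,\epsilon$, with $h$ in the space $\mathcal S_d$ of homogeneous polynomials of degree $d$. The right hand side is then the product of a non-zero constant and of
\[
\partial_\epsilon\Phi\big(F(X(y))\big)\cdot\big(h(X(y))-h(X'(y))\big).
\]
By the density of $\Omega_0$, if all our forms vanish at $h\,\epsilon$ then $h$ belongs to
\[
\mathcal K:=\{h\in\mathcal S_d: h(X)=h(X')\mbox{ on }\Omega\}.
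\]
Hence the codimension of $\mathcal K$ in $\mathcal S_d$ is at most $R$.

Consider now the linear map
\[
\mathcal S_{d-1}\longrightarrow(\mathcal S_d/\mathcal K)^2,\qquad g\longmapsto(gA_1,\,gA_2).
\]
If $g$ is in its kernel, then $A_i(X)g(X)=A_i(X')g(X')$ for $i=1,2$. By the choice of $A_1$ and $A_2$, we get $g(X)=0$ on $\Omega$. So $g$ vanishes on an open subset of $Z$, hence on $Z$.

Choose homogeneous coordinates with $[0:\dots:0:1]\notin Z$. The projection from this point maps $Z$ onto $\P^{k-1}$, so no non-zero polynomial in the first $k$ variables vanishes on $Z$. Our linear map is therefore injective on a subspace of dimension $\binom{d+k-2}{k-1}$. Its target has dimension at most $2R$, and the proof is complete.
\end{proof}

\section{Proof of the main results}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{t:mult}]
By Proposition \ref{p:rank} and the definition of $\kappa$, there are $\kappa k$ passages with independent forms and distinct last critical points. We divide them into $\kappa$ groups of $k$ passages, and each group will produce one cycle. Let $\mathcal E\subset\mathcal P$ be a subspace of dimension $\kappa k$ on which the $\kappa k$ forms are linear coordinates. Let $r_0$ be as in Proposition \ref{p:limit} for all these passages.

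The construction below is carried out for all the groups at the same time, with a common parameter $\mu\in\mathcal E$. We omit the index of the group from the notation. So we denote by $\psi_i$, $i\in\Z/k\Z$, the passages of a group, by $n_i$ their lengths, and by $\theta_i$, $c_i$, $\ell_i$ the associated charts, entry points and forms. We denote by $w\in\C^k$ the multipliers prescribed for this group.

\subsection*{Connecting the passages}
As $G$ is irreducible, there are $h_1=I,h_2,\dots,h_k\in G$ such that the vectors $\nu_i:=h_i^{-1}\nu$ are linearly independent. Let $t^0$ be an isolated point given by Proposition \ref{p:nil} for these vectors. Choose $\sigma_i^0\in\C$ with $(\sigma_i^0)^{M-1}=t_i^0$.

Choose $\gamma_i\in\Gamma$ such that the linear part of $\psi_{i+1}\gamma_i$ is a scalar multiple of $h_{i+1}h_i^{-1}$. Given an integer $s\geq1$, set
\[
\tau_i(v):=\psi_{i+1}\gamma_i(\alpha^sv),\qquad y_i:=\tau_i^{-1}(0).
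\]
Then
\begin{equation}\label{e:trans}
f^{qs}\circ\Theta=\theta_{i+1}\circ\tau_i .
\end{equation}
The lift $\gamma_i(\alpha^s\,\cdot)$ sends $y_i$ to $\psi_{i+1}^{-1}(0)$. Hence $y_i$ lies on no mirror, and in particular $y_i''\neq0$. Define $v_i^0\in V$ and, using all the groups, $\mu^0\in\mathcal E$ by
\[
v_i^0:=(y_i',\,\sigma_i^0y_i''),\qquad\ell_i(\mu^0)=\big(1-(\sigma_i^0)^M\big)(y_i'')^M .
\]
The points $y_i$ tend to $0$ as $s\to\infty$. We fix $s$ so large that $|v_i^0|<r_0$, $|\mu^0|<r_0$, and that \eqref{e:local} holds near each $y_i$.

\subsection*{The transition maps}
For $m$ large, we set $N_i:=n_i+qm+qs$. For $(v,\mu)$ close to $(v_i^0,\mu^0)$ we define
\[
P_{i,m}(v,\mu):=\theta_{i+1}^{-1}\circ f_\lam^{N_i}\circ\theta_i(\alpha^{-m}v),\qquad\mbox{ where }\lam=\alpha^{-Mm}\mu .
\]
The function $(v'')^M+\ell_i(\mu)$ takes the value $(y_i'')^M\neq0$ at $(v_i^0,\mu^0)$. Let $\varrho_i(v,\mu)$ be its holomorphic $M$-th root that takes the value $y_i''$ at this point.

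By Proposition \ref{p:limit}, \eqref{e:local} and \eqref{e:trans}, the maps $P_{i,m}$ are well defined on a fixed neighbourhood of $(v_i^0,\mu^0)$, and they converge there uniformly to
\[
P_i(v,\mu):=\tau_i\big(v',\varrho_i(v,\mu)\big).
\]
By Cauchy's estimates, their differentials converge as well. For some non-zero constant $C_i$, we have
\begin{equation}\label{e:diff}
d_vP_i(v,\mu)=C_i\,h_{i+1}h_i^{-1}\,B_\nu\big((v''/\varrho_i(v,\mu))^{M-1}\big).
\end{equation}

\subsection*{Solving the equations}
We denote by $S_j$ the $j$-th elementary symmetric function, applied to a point of $\C^k$ or to the eigenvalues of a matrix. For each group, consider the equations
\begin{align}
P_{i,m}(v_i,\mu)&=\alpha^{-m}v_{i+1}, & i&\in\Z/k\Z,\label{e:close}\\
S_j\big(d_vP_{k,m}(v_k,\mu)\cdots d_vP_{1,m}(v_1,\mu)\big)&=\alpha^{-jkm}S_j(w), & 1&\leq j\leq k.\label{e:spec}
\end{align}
Altogether, this is a system of $\kappa(k^2+k)$ scalar equations. The unknowns are the points $v_i$ of all the groups and $\mu\in\mathcal E$, which also gives $\kappa(k^2+k)$ scalars.

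As $m\to\infty$, the system converges uniformly, near $(v^0,\mu^0)$, to the following one: for each group, $P_i(v_i,\mu)=0$ for all $i$, and the product $d_vP_k\cdots d_vP_1$ is nilpotent. We claim that $(v^0,\mu^0)$ is an isolated solution of this limit system.

Indeed, the equation $P_i(v_i,\mu)=0$ means that $v_i'=y_i'$ and $\varrho_i=y_i''$. Its solutions near $(v^0,\mu^0)$, for all $i$ and all groups, are thus parametrized by the numbers $\sigma_i:=v_i''/y_i''$, close to $\sigma_i^0$, through
\[
v_i=(y_i',\sigma_iy_i''),\qquad\ell_i(\mu)=(1-\sigma_i^M)(y_i'')^M .
\]
Here we use that the forms $\ell_i$ are coordinates on $\mathcal E$. Since $h_i$ is unitary, we have $h_i^{-1}B_\nu(t)h_i=B_{\nu_i}(t)$. As $h_{k+1}=h_1=I$, we deduce from \eqref{e:diff} that
\[
d_vP_k\cdots d_vP_1=C_1\cdots C_k\,\Pi\big(\sigma_1^{M-1},\dots,\sigma_k^{M-1}\big).
\]
By the choice of $t^0$, this matrix is nilpotent for $\sigma=\sigma^0$, and for no other $\sigma$ nearby. This proves the claim.

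An isolated zero of a holomorphic map between spaces of the same dimension has positive local degree, and so it persists under uniformly small perturbations. Hence, for all $m$ large, the system \eqref{e:close}--\eqref{e:spec} has a solution $(v,\mu)$, which tends to $(v^0,\mu^0)$ as $m\to\infty$. The corresponding parameter $\lam=\alpha^{-Mm}\mu$ tends to $0$.

Set $p_i:=\theta_i(\alpha^{-m}v_i)$ and $N:=N_1+\dots+N_k$. By \eqref{e:close} we have $f_\lam^{N_i}(p_i)=p_{i+1}$, and so $f_\lam^N(p_1)=p_1$. In the charts $\theta_i$ and $\theta_{i+1}$, the differential of $f_\lam^{N_i}$ at $p_i$ is $\alpha^md_vP_{i,m}(v_i,\mu)$. By \eqref{e:spec}, the eigenvalues of the differential of $f_\lam^N$ at $p_1$ are the coordinates of $w$.

\subsection*{Periods}
It remains to check that $p_1$ has exact period $N$, and that different groups give different cycles. The points $f_\lam^j(p_i)$, $0\leq j<N_i$, are of three kinds.
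\begin{itemize}
\item The first $n_i$ converge, as $m\to\infty$, to the points $f^j(c_i)$, $0\leq j<n_i$.
\item The next $qm$ belong to $\bigcup_{0\leq j<q}f_\lam^j(\chi(\mathcal U))$, by Proposition \ref{p:limit}. By the choice of $\mathcal U$, they stay at a definite distance from the critical set of $f$.
\item The last $qs$ converge to the points $f^j(\Theta(y_i))$, $0\leq j<qs$. These points and their images lie outside $D$, so they are not critical for $f$.
\end{itemize}
Let $\zeta_1$ be the last critical point of the passage $\psi_1$ of a given group. It appears exactly once in the orbit of $c_1$, at a time smaller than $n_1$. It does not appear in the orbit of any other of the $\kappa k$ entry points, since it would then be the last critical point of the corresponding passage.

Hence, for $m$ large, a small fixed ball around $\zeta_1$ is visited exactly once by the sequence $f_\lam^j(p_1)$, $0\leq j<N$, and is not visited by the cycles of the other groups. So the period is exactly $N$ and the $\kappa$ cycles are distinct. Since $N\geq kqm$, the proof is complete.
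\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
We have $\binom{d+k-2}{k-1}+1\geq\frac{k(k+1)}2+1\geq2k$, so $\kappa(k,d)\geq1$. It is enough to apply Theorem \ref{t:mult} with all the multipliers equal to $0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:robust}]
The maps with an attracting cycle form an open subset of $\Hd$, whose closure contains $f$ by Theorem \ref{t:main}. The basin of such a cycle is contained in the Fatou set, which does not meet the support of the equilibrium measure. Moreover, a small neighbourhood of the cycle is mapped into itself, which prevents transitivity.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:siegel}]
Apply Theorem \ref{t:mult} with multipliers $e^{2\pi i\vartheta_1},\dots,e^{2\pi i\vartheta_k}$, where $(1,\vartheta_1,\dots,\vartheta_k)$ is a Diophantine vector. By Siegel's linearization theorem in several variables (see \cite{Pos}), the return map is locally conjugate to a diagonal unitary map. A sequence of its iterates then converges to the identity near the periodic point, and hence on the Fatou component of this point.
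\end{proof}

\end{document}
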